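\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
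\newcommand{\HFh}{\widehat{HF}}

\begin{document}

\title{Movies of graphs, left-orders, and L-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible rational homology $3$-sphere which is not an L-space has a left-orderable fundamental group. This is one of the two implications in the conjecture of Boyer, Gordon and Watson. The link surgery formula, applied to the double of a graph exterior, shows that certain systems of piecewise linear equations and sign conditions on the edges of a graph have non-zero solutions. For a suitable graph, these solutions approximate an invariant order.
\end{abstract}

\maketitle

\section{Introduction}

Boyer, Gordon and Watson conjectured that, for an irreducible rational homology $3$-sphere, having a left-orderable fundamental group is equivalent to not being an L-space \cite[Conjecture 1]{BGW}. We prove the implication which produces an order, with no restriction on the manifold. Floer homology is taken over $\F=\Z/2$ throughout.

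\begin{theorem}\label{main}
Let $Y$ be a rational homology $3$-sphere which is not an L-space. Then $\pi_1(Y)$ has a non-trivial left-orderable quotient. If $Y$ is irreducible, then $\pi_1(Y)$ is left-orderable.
\end{theorem}

For graph manifolds the opposite implication is the main theorem of Boyer and Clay \cite{BC2}, who left the present one open in that class. Hanselman, Rasmussen, Rasmussen and Watson \cite{HRRW}, and independently S.~Rasmussen \cite{Ra}, settled the graph manifold case using the slope detection theory of \cite{BC1}. Orders have also been found on toroidal integer homology spheres \cite{BGH}, on many families of Dehn fillings (for instance \cite{CuD,Zu,Zh}), and on a large part of a census of hyperbolic manifolds \cite{Du}. These constructions use foliations, flows or representations adapted to the manifold. We obtain the order from the Floer complex itself.

\begin{corollary}\label{cor}
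$(1)$ A rational homology $3$-sphere with a co-oriented taut foliation has a left-orderable fundamental group.

$(2)$ Let $K\subset S^3$ be a non-trivial knot and $r>0$ a rational number such that $S^3_r(K)$ is irreducible. Then $\pi_1(S^3_r(K))$ is left-orderable, except possibly when $K$ has a positive L-space surgery and $r\ge 2g(K)-1$.
\end{corollary}

The Floer-theoretic part of the argument is an existence theorem for real weights on the edges of a graph. A \emph{movie} is a graph in $Y$ whose edges come and go, together with a sequence of cycles, called \emph{tests}. Each test bounds a disc missing the edges present at that moment. A weight \emph{passes} a test if it vanishes along the cycle or takes both signs along it. Precise definitions are in \S\ref{sec:movies}.

\begin{theorem}\label{exist}
Let $Y$ be a rational homology $3$-sphere which is not an L-space. Let $\Gamma$ be a movie in $Y$, and let $K_0\subset\Gamma$ be a connected subgraph, present at time $0$, whose exterior is a handlebody. For every admissible map $\Xi$ there is a weight $w$ on $\Gamma$ such that

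$(1)$ $w$ passes every test;

$(2)$ $\Xi(w)=0$;

$(3)$ $w$ does not vanish identically on $K_0$.
\end{theorem}

Sign conditions of this kind occur in the work of Calegari and Dunfield on triangulations \cite{CaD,Du} and in that of Levine and Lewallen on strong L-spaces \cite{LL}. Passing the tests does not by itself give an order, because the relations of $\pi_1(Y)$ which an order must respect need not bound discs disjoint from the graph. The equations in (2), one for each vertex but one, overcome this. We use them to sort a large finite set of paths by height, so that the relations can be tested one level at a time.

Theorem \ref{exist} rests on Zemke's extension \cite{Ze} of the link surgery formula of Manolescu and Ozsv\'ath \cite{MO}, and on Juh\'asz's adjunction inequality \cite{Ju}. Our treatment of the surgery algebra is modelled on sheaves on a nodal cubic curve, which Lekili and Perutz related to Dehn surgery \cite{LP}. The inequalities that result resemble those in Ghys's description of circle actions \cite{Gh}. Lemma \ref{cut} is a version of the normal form for surfaces in $4$-space \cite{KSS}.

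We do not address the converse of Theorem \ref{main}, and we do not construct foliations. See \cite{Ma} for a recent account of that side of the problem.

\begin{question}
Is there a movie for which the weights given by Theorem \ref{exist} directly determine a co-oriented taut foliation?
\end{question}

Definitions are collected in \S\ref{sec:movies}. In \S\ref{sec:sort} we build a movie whose weights order paths. In \S\ref{sec:cut} we modify an arbitrary movie so that all of its tests can be imposed at once. The surgery formula is turned into a sheaf on the space of weights in \S\ref{sec:sheaf}, and Theorem \ref{exist} is proved in \S\ref{sec:exist}. Theorem \ref{main} and its corollary are deduced in \S\ref{sec:main}.

\section{Weights and movies}\label{sec:movies}

Throughout, $Y$ is an oriented rational homology $3$-sphere, and graphs and discs in $Y$ are piecewise linear.

\subsection{Weights}
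Let $\Gamma$ be a finite connected graph with edge set $E$ and vertex set $V$, where $|V|\ge2$. A \emph{weight} is a real $1$-cochain $w\in\R^E$. Its value on an edge traversed from $x$ to $y$ is written $w(x,y)$. For $h\in\R^V$ we have $\delta h(x,y)=h(y)-h(x)$.

A weight \emph{passes} an embedded cycle $c$ if its values on the coherently oriented edges of $c$ are all zero or include both signs. Every $\delta h$ passes every cycle. If $w$ passes a triangle $xyz$, then
\begin{equation}\label{tri}
w(x,y)\ge0 \text{ and } w(y,z)\ge0 \ \Longrightarrow\ w(x,z)\ge0,
\end{equation}
and the conclusion is strict if either hypothesis is.

\subsection{Movies}
\begin{definition}
A \emph{movie} in $Y$ consists of an embedded finite connected graph $\Gamma\subset Y$, embedded discs $D_1,\dots,D_m$ whose boundaries $c_1,\dots,c_m$ are cycles of $\Gamma$, and a non-empty interval of integers $I_e\subset[0,m+1]$ for each edge $e$. We say that $e$ is \emph{present at time $k$} if $k\in I_e$. We require that the edges of $c_k$ be present at time $k$, and that the interior of $D_k$ miss the vertices and all edges present at time $k$. The cycles $c_k$ are the \emph{tests}.
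\end{definition}

The discs may meet one another, and they may meet edges which are not present.

\subsection{Admissible maps}
Choose a root $x_0\in V$, and identify $\R^{V\setminus x_0}$ with the functions on $V$ which vanish at $x_0$.

\begin{definition}
A map $\Xi\colon\R^E\to\R^{V\setminus x_0}$ is \emph{admissible} if it is Lipschitz, $\Xi(tw)=t\,\Xi(w)$ for $t\ge0$, and the self-map $\Xi\circ\delta$ of $\R^{V\setminus x_0}$ vanishes only at $0$ and has odd degree.
\end{definition}

\section{Ordering paths}\label{sec:sort}

This section uses no Floer homology. Fix a simplicial triangulation $\cT$ of $Y$, a vertex $v_0$, and for each vertex $v$ an edge path $\tau_v$ from $v_0$ to $v$. Let $\rho$ be an integer greater than the lengths of the $\tau_v$. Let $W_v$ be the set of edge paths from $v_0$ to $v$ of length at most $\rho$. Set $n_v=|W_v|$ and $n=\max_v n_v$.

\subsection{The graph}
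Divide each edge of $\cT$ into $2n+2$ segments. The resulting graph $\Theta$ is bipartite. Call its vertices \emph{sites}, and call a site even or odd so that the vertices of $\cT$ are even.

The \emph{grid} has a vertex $(p,t)$ for each site $p$ and each $t\in\{0,\dots,3n+1\}$ of the same parity as $p$. It has edges from $(p,t)$ to $(p,t+2)$, and from $(p,t)$ to $(q,t+1)$ for adjacent sites $p,q$. We name the following subgraphs.
\begin{itemize}
\item The \emph{ladder} $K_v$ is the part over a vertex $v$ of $\cT$. Its vertices are the \emph{rungs} $a^v_k=(v,2k)$.
\item The \emph{strip} $K_e$ is the part over a closed edge $e$ of $\cT$.
\item The \emph{cylinder} $K_\Delta$ is the part over the boundary of a triangle $\Delta$ of $\cT$.
\item $K_0$ is the part with $t\le1$. It is a copy of $\Theta$.
\end{itemize}
The graph $\Gamma$ is obtained by adding two kinds of \emph{apex} to the grid. For each triangle $\Delta$ and each vertex $y$ of $K_\Delta$, add a vertex $o(\Delta,y)$ joined to every vertex of $K_\Delta$. For each $\gamma\in W_v$, add a vertex, also called $\gamma$, joined to every rung of $K_v$. We call $K_\Delta$ and $K_v$ the \emph{bases} of these apexes. The tests are the triangles spanned by an apex and an edge of its base.

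\begin{lemma}\label{ismovie}
There is a movie in $Y$ with this graph and these tests, in which $K_0$ is present at time $0$ and is isotopic to the $1$-skeleton of $\cT$.
\end{lemma}

\begin{proof}
We describe a process in which edges are inserted and deleted, and the graph present is moved by ambient isotopies. Undoing each isotopy on the rest of the process, and putting each new vertex and edge in general position with respect to the deleted ones, gives a movie.

Start with $K_0=\Theta\subset Y$. Give each $o(\Delta,y)$ its own parallel copy of $\Delta$, so that the copies have common boundary and disjoint interiors. Place the apex at the centre of its copy and join it radially to the sites of $\partial\Delta$. Place each $\gamma\in W_v$ at the end of a short arc issuing from $v$. Call this the standard position. In it, each test containing an edge of $\Theta$ bounds a disc whose interior misses the graph. Perform these tests.

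Suppose that the graph present is in standard position, with a site $p$ occupied by $(p,t)$ and its neighbours occupied by vertices with second coordinate $t+1$. We advance $p$ as follows. Delete the grid edges at $(p,t)$. What remains at $(p,t)$ is a star of edges leading to apexes. Insert a nearby copy of this star, with the same apexes and with centre $(p,t+2)$, and insert the short edge between the two centres. The thin triangles between the two stars have interiors missing the graph. Perform the corresponding tests, and delete the old star and the short edge. Move the new star into the old position, insert the grid edges from $(p,t+2)$ to the neighbouring vertices, and perform the tests containing them. The graph is again in standard position.

Advance all even sites, then all odd sites, and so on. Every edge of $\Gamma$ is inserted exactly once, and every test is performed.
\end{proof}

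\subsection{The equations}
The root is the constant path. Orient the edges of $\cT$. For each other vertex $x$ of $\Gamma$, define a function $\Xi_x(w)$ as follows.

\begin{itemize}
\item[(E1)] If $x=o(\Delta,y)$, it is $w(x,y)$.
\item[(E2)] If $x=a^v_k$, it is the $r_k$-th smallest of the $n_v$ numbers $w(x,\gamma)$, $\gamma\in W_v$. Here $r_k=\min(\max(k,1),n_v)$.
\item[(E3)] If $x\in K_0$ lies over the interior of an edge $e$, it is $w(x,x')$. Here $x'$ is the neighbour of $x$ in $K_0$ in the direction of the initial vertex of $e$.
\item[(E4)] If $x=(p,t)$ lies over the interior of an edge and $t\ge2$, it is $\max(w(x,x'),w(x,x''))$. Here $x',x''$ are the two neighbours of $x$ with second coordinate $t-1$.
\item[(E5)] If $x$ is a path $\gamma=\gamma'e$ with last edge $e$, it is $\beta(\gamma,\gamma')-\beta(\gamma',\gamma)$. Here $\beta(y,z)$ is the maximum, over embedded paths from $y$ to $z$ whose interior vertices lie in $K_e$, of the least weight along the path.
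\end{itemize}

Let $K$ be a ladder, strip or cylinder. For vertices $y,z$ of $K$, write $y\preceq z$ if some walk in $K$ from $y$ to $z$ has all weights non-negative. Write $y\sim z$ if $y\preceq z\preceq y$.

\begin{lemma}\label{compare}
Suppose that $w$ passes all tests and that the functions {\rm(E1)--(E4)} vanish at $w$.

$(1)$ In a cylinder, a closed walk with non-negative weights has all weights zero.

$(2)$ Each ladder satisfies $a^v_k\preceq a^v_{k+1}$. Each $\gamma\in W_v$ is joined by an edge of weight zero to a rung $[\gamma]=a^v_k$ with $1\le k\le n_v$. For any rung $a$ of $K_v$, the sign of $w(\gamma,a)$ is that of the comparison of $[\gamma]$ with $a$. Every rung is equivalent to some $[\gamma]$.

$(3)$ Any two rungs of a strip are comparable in that strip.

$(4)$ The function {\rm(E5)} is positive, zero or negative according as $[\gamma]\prec[\gamma']$, $[\gamma]\sim[\gamma']$ or $[\gamma]\succ[\gamma']$.
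\end{lemma}

\begin{proof}
(1) Suppose that the walk lies in $K_\Delta$ and has an edge of positive weight starting at $y$. Put $o=o(\Delta,y)$, so that $w(o,y)=0$. Applying \eqref{tri} around the walk gives $w(o,y)>0$, a contradiction.

(2) We omit $v$ from the rungs. Suppose that $w(a_k,a_{k+1})<0$. At least $r_{k+1}\ge r_k$ paths $\gamma$ have $w(\gamma,a_{k+1})\ge0$. By \eqref{tri} they all have $w(a_k,\gamma)<0$, contrary to (E2). So the ladder is increasing, and the sign of $w(\gamma,a_k)$ is non-decreasing in $k$.

By (E2), $w(\gamma,a_1)\le0\le w(\gamma,a_{n_v})$. Suppose that $w(\gamma,a_k)<0<w(\gamma,a_{k+1})$ for some $1\le k<n_v$. Then $w(a_k,a_{k+1})>0$. At least $k$ paths $\gamma'$ have $w(a_k,\gamma')\le0$, and at least $n_v-k$ have $w(a_{k+1},\gamma')\ge0$. These two sets are disjoint by \eqref{tri}, and neither contains $\gamma$. This is impossible, so $[\gamma]$ exists. The assertion about signs follows by applying \eqref{tri} along the ladder, and the last assertion then follows from (E2).

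(3) Number the sites of the edge $0,\dots,2n+2$ from its initial vertex. Write $a_i=(0,2i)$ and $b_j=(2n+2,2j)$. By (E3), (E4) and induction on $t$, each vertex $(p,t)$ over the interior of the edge is equivalent either to some $a_{i'}$ with $2i'\le\max(t-p,0)$, or to some $b_{j'}$ with $2j'\le t-(2n+2-p)$.

By (2) it suffices to compare $a_i$ and $b_j$ for $1\le i,j\le n$. Let $z=(n+1+j-i,\ n+1+i+j)$. By (E4), the diagonal paths from $a_i$ and from $b_j$ to $z$ have non-negative weights. Thus $a_i\preceq z$ and $b_j\preceq z$. On the other hand, $z$ is equivalent to some $a_{i'}$ with $i'\le i$ or to some $b_{j'}$ with $j'\le j$. Hence $b_j\preceq a_i$ or $a_i\preceq b_j$.

(4) By (2), $\beta(\gamma,\gamma')\ge0$ if and only if $[\gamma]\preceq[\gamma']$. By (1), $\beta(\gamma,\gamma')>0$ implies $[\gamma]\prec[\gamma']$. The same holds with the two paths exchanged. Now use (3).
\end{proof}

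By (1) and (3), the comparison of two rungs is the same in every ladder, strip or cylinder containing both.

\begin{lemma}\label{adm}
The map $\Xi=(\Xi_x)$ is admissible.
\end{lemma}

\begin{proof}
It is Lipschitz and positively homogeneous. Deform $\Xi(\delta h)$ linearly, replacing each function (E5) by $h(\gamma')-h(\gamma)$. At a zero of any map in this homotopy, Lemma \ref{compare} applies to $\delta h$. It shows that (E5) has the same sign as $h(\gamma')-h(\gamma)$. So $h$ vanishes on all paths, and then (E1)--(E4) give $h=0$. By homogeneity the homotopy is proper.

Order the vertices as follows: paths by length, then rungs, then the rest of $K_0$ along the oriented edges, then the remaining grid vertices by $t$, then the apexes $o(\Delta,y)$. At the end of the homotopy, the $x$-coordinate of the map is $-h(x)$ plus a continuous function of the earlier values of $h$. Such a map is a homeomorphism, so its degree is $\pm1$.
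\end{proof}

\begin{proposition}\label{paths}
Suppose that $w$ passes all tests, that $\Xi(w)=0$, and that $w$ is not identically zero on $K_0$. Then each $W_v$ has a total preorder with the following properties, whenever the paths named have length at most $\rho$.

$(1)$ $\gamma\preceq\gamma'$ if and only if $\gamma e\preceq\gamma'e$.

$(2)$ Two paths which differ by a backtrack, or by a move across one triangle of $\cT$, are equivalent.

$(3)$ For some edge $e$, traversed from $u$ to $v$, the paths $\tau_ue$ and $\tau_v$ are not equivalent.
\end{proposition}

\begin{proof}
Compare paths by comparing their rungs $[\gamma]$. By Lemma \ref{compare}(4) we have $[\gamma e]\sim[\gamma]$ in $K_e$, which gives (1). It also gives $[\gamma e\bar e]\sim[\gamma]$. If $e_1e_2$ and $e_3$ are the two routes between two vertices of a triangle $\Delta$, then $[\gamma e_1e_2]\sim[\gamma]\sim[\gamma e_3]$ in $K_\Delta$. Together with (1), this proves (2).

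If (3) fails, then (1) and induction on length show that every element of $W_v$ is equivalent to $\tau_v$. Hence all rungs of any strip are equivalent. By (E3), all edges of $K_0$ in that strip have weight zero except possibly the last. The last edge joins equivalent vertices, so it has weight zero by Lemma \ref{compare}(1). This contradicts the hypothesis on $K_0$.
\end{proof}

\section{Cutting the discs of a movie}\label{sec:cut}

From here to the end of \S\ref{sec:exist}, $\Gamma$ and $K_0$ are as in Theorem \ref{exist}.

\subsection{Auxiliary edges}
We first add edges in general position, without adding vertices. Add a forest $\Phi$ so that $\Gamma^-=K_0\cup\Phi$ contains every vertex and collapses to $K_0$. Its edges are present only at time $0$. Add also a spanning tree $\Gamma^+$, whose edges are present only at time $m+1$. The result is still a movie. The map $\Xi$, which ignores the new edges, is still admissible. We keep the names $\Gamma$ and $E$.

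Let $Y^\circ$ be $Y$ with a small open ball removed around each vertex. Edges become properly embedded arcs in $Y^\circ$. For a graph $\Gamma'$ with vertex set $V$, let $N(\Gamma')$ be its exterior and let $\alpha_e\subset\partial N(\Gamma')$ be the meridian of the edge $e$. A properly embedded disc in $N(\Gamma')$ \emph{reads} a cycle $c=\sum c_e e$, where $c_e\in\{0,\pm1\}$, if its boundary crosses each $\alpha_e$ exactly $|c_e|$ times, in the direction given by $c$.

\subsection{Two families of loops}
A \emph{loop} is an edge whose two ends are at the same vertex.

\begin{lemma}\label{cut}
We can add to $\Gamma$ a finite set of loops $C=C^+\sqcup C^-$, with $C^+$ and $C^-$ linearly ordered, so that the following hold.

$(1)$ For each $k$, some disc in $N(\Gamma\cup C)$ reads the sum of $c_k$ and a combination of loops in $C$.

$(2)$ Each $c\in C^\pm$ is read by a disc in $N(\Gamma^\pm\cup\{c'\in C^\pm: c'\le c\})$.
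\end{lemma}

\begin{proof}
Regard $D_k$ as a disc in $Y^\circ$. Its boundary alternates between the edges of $c_k$ and arcs in $\partial Y^\circ$, which we call \emph{corners}. Isotope the discs near their boundary edges so that, in a thin tube about any edge $e$, the discs containing $e$ are distinct pages of an open book with binding $e$. Elsewhere put them in general position. An edge meeting the interior of $D_k$ is either \emph{past}, meaning $I_e<k$, or \emph{future}, meaning $I_e>k$. Edges of $\Gamma^-$ can only be past, and edges of $\Gamma^+$ can only be future.

We choose trees $\Lambda_k\subset D_k$ inductively. Let $P_k$ be the finite set of points at which the interior of $D_k$ meets a past edge or one of $\Lambda_1,\dots,\Lambda_{k-1}$. Choose an arc $u_k\subset D_k$ which starts on a corner, otherwise lies in the interior, and contains $P_k$. Join $u_k$ and the edges of $c_k$ by further arcs to form a tree $\Lambda_k$. We arrange that $\Lambda_k$ meets the corners only at the ends of the edges and at the foot of $u_k$, that it misses the future edges, and that its new arcs are transverse to the later discs.

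Choose $0<\varepsilon_1\ll\dots\ll\varepsilon_m\ll1$. Let $U_k\subset Q_k$ be regular neighbourhoods in $D_k$ of $u_k$ and of $\Lambda_k$, of widths $\varepsilon_k$ and $2\varepsilon_k$. For $j<k$,
\begin{equation}\label{nest}
Q_j\cap D_k\ \subset\ \operatorname{int}U_k\ \cup\ (\text{edges common to }c_j\text{ and }c_k).
\end{equation}
The set $U_k$ is a half-disc attached to a corner. Since $\Lambda_k$ is a tree containing the edges of $c_k$, each component of $\overline{D_k\setminus Q_k}$ is also a half-disc attached to a corner. The frontiers of these half-discs are the loops of \emph{stage $k$}. Put the frontier of $U_k$ in $C^+$ and the others in $C^-$.

By \eqref{nest}, the loops of earlier stages meet $D_k$ only in the interior of $U_k$, and the loops of later stages miss $Q_k$. In particular, all the loops are disjoint. The past edges meet $D_k$ only in the interior of $U_k$, and the future edges miss $Q_k$. So the interior of the disc $\overline{Q_k\setminus U_k}$ misses $\Gamma\cup C$. This gives (1).

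The half-disc $U_k$ misses $\Gamma^+$ and the loops of later stages. The half-discs outside $Q_k$ miss $\Gamma^-$, the loops of earlier stages, and one another. Order $C^+$ by decreasing stage and $C^-$ by increasing stage. This gives (2).
\end{proof}

\section{A sheaf on the space of weights}\label{sec:sheaf}

\subsection{The surgery module}\label{zemke}
We use Zemke's surgery algebra with the variable $U$ set to zero, and denote it by $\cK$. Put $R=\F[\cU,\cV]/(\cU\cV)$. A left $\cK$-module consists of an $R$-module $M_0$, an $\F[T^{\pm1}]$-module $M_1$, and linear maps $\sigma,\tau\colon M_0\to M_1$ such that
$$\sigma\cV=T\sigma,\qquad\sigma\cU=0,\qquad\tau\cU=T^{-1}\tau,\qquad\tau\cV=0.$$
The module of a solid torus is $\cD=(R,\F[T^{\pm1}])$, with $\sigma(1)=\tau(1)=1$.

Let $J$ be an oriented, longitudinally framed link in a closed oriented $3$-manifold $Z$. Its components $J_e$ need not be null-homologous. Zemke \cite{Ze} associates to $J$ a finitely generated type-$D$ module $\cX(J)$ over a tensor product of surgery algebras, one for each component. We take the $U$-adic version and set every $U_e$ to zero, so that no completions remain. Assigning a $\cK$-module $M_e$ to each component gives a chain complex $\cX(J)\boxtimes\bigotimes_eM_e$, which is an exact functor of each $M_e$. We need the following properties; see \cite[\S1.2, Theorems 1.1, 1.5 and 9.1, and \S9.1]{Ze}.

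\begin{itemize}
\item[(Z1)] The generators are indexed by the sublinks $J_I$, where $I$ is the set of components in idempotent $0$. Omitting the terms involving $\sigma$ or $\tau$, the part indexed by $I$ is the link Floer complex of $(Z,J_I)$. Each $J_e$ with $e\notin I$ contributes a free basepoint and twists the coefficients, with $T_e$ recording intersections with $J_e$.

\item[(Z2)] Inverting $\cV_e$ erases $J_e$, retains one of its two basepoints, and twists the coefficients by $J_e$. The terms involving only $\sigma_e$ give a homotopy equivalence from this complex to the part indexed by $I\setminus e$, preserving spin$^c$ structures on $Z$. The same holds for $\cU_e$, $\tau_e$ and the other basepoint. The remaining terms are higher homotopies, which respect spin$^c$ structures in the same way.

\item[(Z3)] Suppose that $J$ has at least two components, and let $J'$ be the link which remains after surgery on $J_e$. Assigning $\cD$ to $J_e$ gives a type-$D$ module homotopy equivalent to $\cX(J')\otimes\F^2$.

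\item[(Z4)] The complexes split over the spin$^c$ structures $\fu$ on the manifold obtained by surgery on all of $J$. The variables $T_e$, $\cV_e$ and $\cU_e^{-1}$ change $\fu$ by the class of the knot dual to $J_e$. The spin$^c$ structures on $Z$ which occur in the summand $\fu$ are cobordant to $\fu$ through the trace of the surgery. The equivalence in (Z3) preserves $\fu$, and the values of Chern classes on surfaces disjoint from $J_e$.
\end{itemize}

The factor $\F^2$ in (Z3) comes from setting $U_e=0$. The equivalence of \cite[Theorem 1.1]{Ze} is linear in $U_e$ and replaces $J_e$ by a free basepoint, and blocking a free basepoint doubles the complex.

We ignore Maslov gradings, and treat an ungraded complex as a $1$-periodic one. Thus shifts are omitted from the notation.

\subsection{Some modules}\label{modules}
For an $\F[T^{\pm1}]$-module $M$, let $\cP(M)=(M\oplus M,M)$, where $\sigma$ and $\tau$ are the two projections. On the first summand $\cV=T$ and $\cU=0$. On the second, $\cU=T^{-1}$ and $\cV=0$. Put
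$$\cP=\cP(\F[T^{\pm1}]),\qquad\cH=\big((\F[\cV^{\pm1}]\oplus\F[\cU^{\pm1}])/R,\ 0\big).$$
There is an exact sequence
\begin{equation}\label{cousin}
0\to\cD\to\cP\to\cH\to0.
\end{equation}
The map $\cP\to\cH$ is the sum of two module maps, one from each summand of $M\oplus M$. We call them the \emph{face maps}. The module $\cH$ is an increasing union of modules of finite length, all of whose composition factors are $(\F,0)$.

Let $M'=\F[T^{\pm1},(1+T)^{-1}]$ and $\cS=\cP(M'/\F[T^{\pm1}])$. Laurent expansion at $\cV=0$ and at $\cU=0$ extends $\cP\to\cH$ to $\cP(M')$. If $\cD'$ is the kernel of the extension, we have exact sequences
\begin{equation}\label{pole}
0\to\cD'\to\cP(M')\to\cH\to0,\qquad0\to\cD\to\cD'\to\cS\to0.
\end{equation}
The second gives a connecting morphism $\cS\to\cD$ in the derived category.

\subsection{Doubles of graph exteriors}\label{doubles}
Let $\Gamma'$ be a connected subgraph of $\Gamma\cup C$ containing every vertex. Let $Z(\Gamma')$ be the double of $N(\Gamma')$. The meridians $\alpha_e$ form a link in $Z(\Gamma')$, which we frame by the surface $\partial N(\Gamma')$. Surgery on $\alpha_e$ attaches a $2$-handle to each half, and so deletes $e$ from the graph. Surgery on all the $\alpha_e$ gives the double of $Y^\circ$, which is
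$$DY^\circ=Y\,\#\,{-Y}\,\#\,(|V|-1)(S^1\times S^2).$$
The knot dual to $\alpha_e$ is the double $L_e$ of the arc $e$.

Let $\cX$ be the surgery module of this link for the graph $\Gamma\cup C$, and let $\ell$ be the number of its components. By (Z3), assigning $\cD$ to the edges outside $\Gamma'$ gives the module for $\Gamma'$, tensored with one copy of $\F^2$ for each such edge.

Since $Y$ is a rational homology sphere, the boundary map identifies $H_2(N(\Gamma'),\partial N(\Gamma');\Q)$ with $H_1(\Gamma';\Q)$. Doubling therefore associates to each cycle $c$ a class $S_c\in H_2(Z(\Gamma');\Q)$ with $\alpha_e\cdot S_c=c_e$. A spin$^c$ structure $\ft$ on $Z(\Gamma')$ has a \emph{degree} $f\in H^1(\Gamma';\Q)$, defined by
$$f(c)=\tfrac12\langle c_1(\ft),S_c\rangle.$$
Adding the Poincar\'e dual of $\alpha_e$ to $\ft$ adds to $f$ the class $e^*$ of the cochain dual to $e$.

A generator of the link Floer complex of a sublink determines one spin$^c$ structure for each choice of one basepoint on every component. Its degree is the mean of their degrees. Retaining a particular basepoint of $\alpha_e$ changes this mean by $\pm\frac12e^*$.

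Suppose that we assign $\cD$ to the edges outside $\Gamma'$, and $\cH$ or some $\cP(M)$ to each edge of $\Gamma'$. In a factor $\cP(M)$, the two summands of $M\oplus M$ correspond by (Z2) to the two basepoints, and we shift their degrees by $\pm\frac12e^*$ accordingly. With this convention the complex splits over $f\in H^1(\Gamma';\Q)$. The two face maps for $e$ change the degree by $\frac12e^*$ and $-\frac12e^*$.

\begin{lemma}\label{vanish}
Assign modules as in the preceding paragraph. Suppose that a disc in $N(\Gamma')$ reads the cycle $c$, and that exactly $k$ edges of $c$ are assigned $\cH$.

$(1)$ If $k\ge1$, the complex is acyclic in degree $f$ unless $|2f(c)|\le k-2$.

$(2)$ If $k=0$, it is acyclic in degree $f$ unless $f(c)=0$. If moreover $c$ is a single loop which is assigned $\cP(M')$, it is acyclic in all degrees.
\end{lemma}

\begin{proof}
Pass to $\Gamma'$ by (Z3). Filter the complex by idempotents, and filter each copy of $\cH$ by submodules of finite length. By (Z1) and (Z2), it suffices to consider the hat link Floer complex, with twisted coefficients and in degree $f$, of the link $J$ formed by the $\alpha_e$ which are assigned $\cH$. The double of the disc is a sphere $S$ representing $S_c$. It meets $J$ in $k$ points, on distinct components.

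Suppose that $k=0$. If $S$ separates, then $c=0$ and there is nothing to prove. Otherwise $S$ lies in an $S^1\times S^2$ summand disjoint from $J$. The twisted complex of this summand is acyclic in non-torsion spin$^c$ structures, and in the torsion structure it is the cone of $1+\prod_eT_e^{c_e}$. This proves (2).

Suppose that $k=1$. Then $J$ has a split component which is the core of an $S^1\times S^2$ summand. That knot has an admissible doubly pointed diagram with no generators, so the complex is acyclic.

Suppose that $k\ge2$. Give the exterior of $J$ meridional sutures. The punctured sphere, with its boundary placed off the sutures, is a nice decomposing surface of Euler characteristic $2-k$. For the trivialization given by the meridional direction, the relative Chern class of a generator takes the value $2f(c)$ on this surface. By Juh\'asz's adjunction inequality \cite[Theorem 4.1]{Ju}, the homology vanishes when $2f(c)<2-k$. That theorem is proved with an admissible diagram having no generators in the excluded spin$^c$ structures, so it holds for twisted coefficients. Reversing the orientation of $S$ gives the other inequality.
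\end{proof}

\subsection{The choice of spin$^c$ structure}\label{choice}
Fix a spin$^c$ structure on $Z(\Gamma\cup C)$ with $c_1=0$. Call a spin$^c$ structure $\fu$ on $DY^\circ$ \emph{integral} if it is cobordant to this one through the trace of the surgery. In an integral summand, the spin$^c$ structures which occur on $Z(\Gamma\cup C)$ differ from the fixed one by combinations of the $\alpha_e$. Their degrees are therefore integral classes.

The integral structures form a non-empty set which is invariant under adding the classes $[L_e]$. These classes generate the free quotient of $H_1(DY^\circ)$, because $\Gamma$ is connected. The combinations of them which come from cycles of $\Gamma$ are torsion. They project onto the summand $H_1(Y)$, because $K_0$ carries $H_1(Y)$. Hence there is an integral torsion structure $\fu$ with any prescribed restriction to $Y$.

Since $Y$ is not an L-space, we can choose that restriction so that its $\HFh$ has dimension greater than $1$. Let $\fs$ be the restriction of $\fu$ to $Y\#{-Y}$. The K\"unneth formula gives
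\begin{equation}\label{big}
\dim\HFh(Y\#{-Y},\fs)>1.
\end{equation}
From now on we work in the summand $\fu$. For $c\in C$ we have $[L_c]=0$, by Lemma \ref{cut}(2). So the modules in \eqref{pole} may be assigned to $c$ without mixing the summands. If $c$ is assigned $\cP$ or $\cS$, the complex splits according to the integer $f(c)$. We write $\cP_0$ and $\cS_0$ for the summands with $f(c)=0$.

\subsection{The sheaf}
Divide $\R$ into the integers and the open intervals between them, and give $\R^E$ the product cell structure. The centres of the cells are the points of $(\frac12\Z)^E$.

Suppose that each loop of $C$ has been assigned one of $\cD$, $\cP_0$, $\cS_0$. To the cell with centre $f$ we attach a complex as follows. Assign $\cP$ to $e\in E$ if $f_e\in\Z$, assign $\cH$ otherwise, and take the part of degree $[f]\in H^1(\Gamma;\Q)$. Since $\fu$ is integral, every degree which occurs is the class of a centre of the appropriate type.

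The face maps go from each cell to the cells having it as a facet. They commute, because they act on different tensor factors. We obtain a complex of cellular sheaves on $\R^E$. As $\cX$ is finitely generated, only finitely many classes $[f]$ occur. So all these sheaves are supported in a closed set
$$X=\{w\in\R^E:\operatorname{dist}(w,\delta\R^V)\le r\}$$
for some $r$.

Let $\Gamma'\subset\Gamma$ be a connected subgraph containing every vertex, and let $\pi_{\Gamma'}$ be the projection onto the coordinates of its edges. It is proper on $X$. The stalks of the derived push-forward under $\pi_{\Gamma'}$ are the cellular cochain complexes of the fibres. In each forgotten coordinate, such a cochain complex is formed from the map $\cP\to\cH$. So \eqref{cousin} gives the following rule.
\begin{itemize}
\item[$(*)$] The stalks of the push-forward under $\pi_{\Gamma'}$ are obtained by assigning $\cD$ to the edges of $\Gamma$ outside $\Gamma'$.
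\end{itemize}

Let $\cF$ be the sheaf obtained by assigning $\cD$ to every loop of $C$. Let $X_0=\{w\in X:w|_{K_0}=0\}$.

\begin{lemma}\label{dims}
$(1)$ The push-forward of $\cF$ under $\pi_{\Gamma^+}$ has constant cohomology, of dimension $2^{\ell-1}\dim\HFh(Y\#{-Y},\fs)$.

$(2)$ $\dim H(X_0;\cF)\le2^{\ell-1}$.
\end{lemma}

\begin{proof}
Suppose that an edge $e$ of $\Gamma'$ cuts off a tree. Then $\alpha_e$ is a $0$-framed unknot in $Z(\Gamma')$, split from the other components. We claim that the push-forward of $\cF$ under $\pi_{\Gamma'}$ is locally constant in the coordinate $e$.

Filtering by the idempotents of the other components, we may argue with a single link Floer complex $A$ containing $\alpha_e$. By (Z2), the two face maps are quasi-isomorphisms if $A\to A[\cU_e^{-1}]$ and $A\to A[\cV_e^{-1}]$ are. For a split unknot, we may take $A$ to be free over $R$ on generators of $\alpha_e$-Alexander grading zero, with no $\cU_e$ or $\cV_e$ in the differential. Since $\fu$ is torsion, its summand lies in Alexander grading zero. There both maps are isomorphisms. This proves the claim.

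(1) The claim applies to every edge of the tree $\Gamma^+$. Here $Z(\Gamma^+)=Y\#{-Y}$, and the link is an unlink with $|V|-1$ components. By the argument above, each stalk is quasi-isomorphic to its hat link Floer complex in the structure $\fs$, tensored with the factors from (Z3). The unlink contributes $2^{|V|-2}\dim\HFh(Y\#{-Y},\fs)$ to the dimension, and each of the other $\ell-|V|+1$ edges doubles it.

(2) The claim applies to the edges of $\Phi$ in $\Gamma^-$. So $H(X_0;\cF)$ is the homology of the stalk at the origin of the push-forward under $\pi_{\Gamma^-}$. By (Z2) and (Z3), this is a summand of the twisted hat Floer homology of $Z(\Gamma^-)$ with $\ell$ basepoints. The coefficient ring is the group ring of the group $\Z^{E^-}$ of $1$-chains on $\Gamma^-$.

The manifold $N(\Gamma^-)$ is a handlebody, so $Z(\Gamma^-)$ is a connected sum of copies of $S^1\times S^2$. Intersection with the $\alpha_e$ embeds $H_2(Z(\Gamma^-))$ in $\Z^{E^-}$. The image is the group $B$ of cycles which are null-homologous in $Y$. With one basepoint and fully twisted coefficients the homology is $\F$, with trivial action \cite{OS1}. With our coefficients it is therefore $\F[\Z^{E^-}/B]$.

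The map $\Z^{E^-}/B\to H_1(DY^\circ)$ given by $e\mapsto[L_e]$ is injective, as one sees by collapsing one half of $DY^\circ$ to a point. By (Z4), each summand $\fu$ thus contains at most one basis element. Each additional basepoint at most doubles the dimension.
\end{proof}

\section{The existence of weights}\label{sec:exist}

We consider four assignments of modules to the loops of $C$:
$$\begin{array}{c|cccc}
&\cF&\cF^-&\cF^+&\cW\\ \hline
C^-&\cD&\cS_0&\cD&\cS_0\\
C^+&\cD&\cD&\cP_0&\cP_0
\end{array}$$
The morphisms $\cS_0\to\cD$ and $\cD\to\cP_0$ of \S\ref{modules} act on different tensor factors. They give a commutative square in the derived category of sheaves on $X$:
\begin{equation}\label{square}
\begin{CD}
\cF^-@>>>\cW\\
@V{i^-}VV@VVV\\
\cF@>{i^+}>>\cF^+
\end{CD}
\end{equation}

\begin{lemma}\label{square-lemma}
$(1)$ If $w$ fails a test, then the stalk of $\cW$ at $w$ is acyclic.

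$(2)$ The morphism $i^\pm$ becomes an isomorphism after push-forward under $\pi_{\Gamma^\pm}$.
\end{lemma}

\begin{proof}
(1) Orient the failed test $c_j$ so that its weights are non-negative and not all zero. Let $f$ be the centre of the cell containing $w$, and let $k$ be the number of edges of $c_j$ with non-integral weight. Each of these edges contributes at least $\frac12$ to $f(c_j)$, and the others contribute non-negative integers. So $2f(c_j)\ge k$ and $f(c_j)>0$. The loops of $C$ have degree zero, and none is assigned $\cH$. Now apply Lemma \ref{vanish} to the disc in Lemma \ref{cut}(1).

(2) Factor $i^\pm$ into morphisms which change the module on one loop $c\in C^\pm$ at a time. We do this in such a way that, when $c$ is changed, the loops $c'>c$ are assigned $\cD$ and the loops $c'<c$ are assigned $\cP_0$ or $\cS_0$. The loops of $C^\mp$ are assigned $\cD$ throughout. By $(*)$, the stalks of the push-forward are then complexes of the kind considered in Lemma \ref{vanish}, for the graph
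$$\Gamma'=\Gamma^\pm\cup\{c'\in C^\pm:c'\le c\}.$$
By Lemma \ref{cut}(2), a disc in $N(\Gamma')$ reads $c$. So Lemma \ref{vanish} shows that we get an acyclic complex by assigning to $c$ any of the following: $\cH$, or $\cP(M')$, or a summand of $\cP$ or $\cS$ with $f(c)\ne0$.

By \eqref{cousin}, $\cD\to\cP_0$ therefore induces a quasi-isomorphism. By \eqref{pole}, $\cD'$ gives an acyclic complex, and so $\cS_0\to\cD$ induces a quasi-isomorphism as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Suppose that the theorem fails. Then every zero of $\Xi$ which passes all tests vanishes on $K_0$.

Put $d=|V|-1$, and write $\pi=\pi_{\Gamma^+}\colon X\to\R^d$. Let $\lambda\colon\R^d\to\R^{V\setminus x_0}$ be the linear isomorphism with $\pi\delta\lambda=\mathrm{id}$. The difference $w-\delta\lambda\pi(w)$ is bounded on $X$. Since $\Xi$ is Lipschitz, $\Xi|_X$ is a bounded distance from the proper map $\Xi\delta\lambda\pi$. Hence $\Xi|_X$ is proper and is properly homotopic to that map.

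As $\Xi\delta$ has odd degree, the pull-backs of the generator of $H^d_c(\R^d;\F)$ under $\Xi$ and under $\pi$ are the same class $\xi\in H_c^d(X;\F)$. From its description in terms of $\pi$ and Lemma \ref{dims}(1), the map
\begin{equation}\label{cup}
\xi\cup{}\colon H(X;\cF)\to H_c(X;\cF)
\end{equation}
is an isomorphism, and both sides have dimension $2^{\ell-1}\dim\HFh(Y\#{-Y},\fs)$. From its description in terms of $\Xi$, the class $\xi$ is supported on the compact set $\Xi^{-1}(0)\cap X$.

We claim that the restriction $H(X;\cF)\to H(X_0;\cF)$ is injective. Let $u$ lie in its kernel, so that $u$ comes from $H(X,X_0;\cF)$. The set $X_0$ is the preimage of a closed set under $\pi_{\Gamma^-}$. By Lemma \ref{square-lemma}(2), $u$ therefore comes from a class $u^-\in H(X,X_0;\cF^-)$. Let $u'\in H(X,X_0;\cW)$ be the image of $u^-$.

Each point of $\Xi^{-1}(0)\cap X$ lies in $X_0$ or fails a test. At a point of the second kind, the stalk of $\cW$ is acyclic by Lemma \ref{square-lemma}(1). So the extension by zero of $\cW|_{X\setminus X_0}$ is acyclic along $\Xi^{-1}(0)\cap X$. It follows that $u'$ restricts to zero on this compact set, and hence that $\xi\cup u'=0$ in $H_c(X;\cW)$.

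By the commutativity of \eqref{square}, $i^+(\xi\cup u)=0$ in $H_c(X;\cF^+)$. By Lemma \ref{square-lemma}(2), $i^+$ is an isomorphism on compactly supported cohomology. Thus $\xi\cup u=0$, and $u=0$ by \eqref{cup}. This proves the claim.

Lemma \ref{dims}(2) now gives
$$2^{\ell-1}\dim\HFh(Y\#{-Y},\fs)\le2^{\ell-1},$$
which contradicts \eqref{big}.
\end{proof}

\section{Irreducible manifolds which are not L-spaces have left-orderable groups}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{main}]
The exterior of the $1$-skeleton of $\cT$ is a handlebody. By Lemmas \ref{ismovie} and \ref{adm}, Theorem \ref{exist} applies to the movie of \S\ref{sec:sort} for every large $\rho$. So for each such $\rho$ we have total preorders as in Proposition \ref{paths}.

Pass to a sequence $\rho\to\infty$ along which the edge $e$ in Proposition \ref{paths}(3) is constant, and along which the comparison of any two edge paths from $v_0$ with a common endpoint is eventually constant. In the limit we obtain a total preorder on all edge paths from $v_0$ to any given vertex. It is preserved by appending a path.

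Two paths which are homotopic rel endpoints are related by finitely many backtracks and moves across triangles, so they are equivalent. The preorder on closed paths therefore descends to a right-invariant total preorder on $G=\pi_1(Y,v_0)$. Since $\tau_ue$ is not equivalent to $\tau_v$, the element $\tau_ue\bar\tau_v$ is not equivalent to the identity.

Thus $G$ acts transitively, by order-preserving bijections, on the totally ordered set $G/{\sim}$, which has more than one element. The group of order-preserving bijections of a totally ordered set is left-orderable. Hence $G$ has a non-trivial left-orderable quotient.

Finally, Boyer, Rolfsen and Wiest \cite[Theorem 1.1]{BRW} showed that the fundamental group of a compact, orientable, irreducible $3$-manifold is left-orderable as soon as it has such a quotient.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A rational homology sphere with a co-oriented taut foliation is irreducible, and it is not an L-space \cite{OS2,Bo,KR}. This gives (1). If $r>0$ and $S^3_r(K)$ is an L-space, then $r\ge2g(K)-1$ \cite{OS3}. This gives (2).
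\end{proof}

\end{document}
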